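\documentclass[11pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage{mathrsfs}

\newcommand{\F}{\widehat F}
\newcommand{\Nb}{\overline{\mathbb N}}
\newcommand{\ov}{\overline}
\newcommand{\Fin}{\mathrm{Fin}}
\newcommand{\PSPACE}{\textup{PSPACE}}
\DeclareMathOperator{\rk}{rk}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}

\title[Stable pairs and the existential theory]{Stable Pairs and the Existential Theory of Free Pro-aperiodic Monoids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20M07, 20M05, 03B25, 68Q70}

\begin{document}
\begin{abstract}
We prove that the existential theory of free pro-aperiodic monoids is \PSPACE-complete. Sentences may use $\omega$-powers, rational constraints and a predicate for finite words, and every atomic formula may be negated. The theory remains decidable when Green's quasi-orders are added. Aperiodic stable pairs are the special case of the equations $xy_i=x$.
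\end{abstract}
\maketitle

\section{Introduction}
This paper gives a compression procedure for the free pro-aperiodic monoid $\F(X)$ and uses it to decide the existential theory of that monoid. The procedure recodes elements injectively, one letter at a time, so it retains inequations as well as equations.

Membership in Malcev and semidirect products with the pseudovariety $\mathbf A$ of aperiodic monoids leads to idempotent pointlikes, to stable pairs and, more generally, to inevitable graphs~\cite{Almeidahyp}. In each case one asks whether certain equations have a solution in $\F(X)$ under rational constraints. Henckell showed that pointlikes and stable pairs are decidable~\cite{Henckell,Henckellstable}. Henckell, Rhodes and Steinberg obtained a description of the maximal stable pairs by profinite methods~\cite[Theorem~6.4]{HRS}, and also settled the equation $xyz=xy$. Since then, pointlikes and idempotent pointlikes have been shown to have witnesses among $\omega$-words~\cite{ACZ}, and pointlikes have been computed for the pseudovarieties defined by a decidable restriction on subgroups~\cite{vGSpoint}. Place and Zeitoun proved that first-order separation, the language form of the problem of pointlike pairs, is \PSPACE-hard and in EXPTIME~\cite{PZ,PZcomplex}. As for negation, McCammond's solution of the word problem for $\omega$-terms~\cite{McCammond} decides inequations without variables.

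Our main result, Theorem~\ref{main}, is that satisfiability in $\F(X)$ of an \emph{arbitrary Boolean combination} of equations between $\omega$-terms, rational constraints and finiteness conditions is \PSPACE-complete. This covers stable pairs and all inevitable graphs, as well as universal sentences such as implications between equations. Through the finiteness predicate it also contains the theorems of Makanin and Plandowski on word equations~\cite{Makanin,Plandowski}, with rational constraints~\cite{DGH}. Theorem~\ref{green} adds Green's quasi-orders and their negations; for that extension we prove decidability, but no complexity bound.

The main difficulty is negation. In a free monoid, two different letters after a common prefix certify an inequation, whereas $a^\omega ab^\omega=a^\omega bb^\omega$ in $\F(X)$. The method of tameness~\cite{AS} does not apply either, because it refutes false sentences in finite quotients. For instance, no $x\in\ov{a^*}$ satisfies $x\ne x^2=x^3$, although there is such an element in every finite aperiodic quotient in which $a\neq a^2$. We therefore have to control how many distinct letters with given properties are available at each stage of the compression.

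Several tools are borrowed. We rely on the discontinuous homomorphism of~\cite{HRS}. The induction in Section~\ref{s:omega} is modelled on that of Place and Zeitoun~\cite{PZ}. Our recoding is Lazard elimination~\cite{Reutenauer} with the exponent $\omega$ allowed, and popping letters out of variables comes from Je\.z's recompression~\cite{Jez}. Lemma~\ref{rank} is close to arguments for distance automata~\cite{Kirsten} and to Jecker's bound on chains of idempotent Boolean matrices~\cite{Jecker}.

We proceed as follows. After fixing the language, we study factorizations into blocks and use them to find witnesses among $\omega$-words. We then introduce the elimination of a letter. As a first case we treat alphabets with many letters of each kind, and afterwards we reduce the general case to this one. The last section is about Green's relations.

\section{Sentences, stable pairs and values}
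For a finite alphabet $\Gamma$, the free pro-aperiodic monoid $\F(\Gamma)$ contains $\Gamma^*$ as a dense set of isolated points~\cite{Almeida:book}. We call the elements of $\Gamma^*$ \emph{words} and the other elements \emph{infinite}. The idempotent $u^\omega=\lim u^k$ satisfies $u^\omega u=u^\omega$ and $(uv)^\omega u=u(vu)^\omega$. Put $\Nb=\mathbb N\cup\{\omega\}$, with $\omega+k=\omega$. The \emph{$\omega$-words} form the least submonoid $W(\Gamma)$ containing $\Gamma$ and closed under $u\mapsto u^\omega$. For infinite $\Gamma$, we define $\F(\Gamma)$ and $W(\Gamma)$ as the unions over all finite subalphabets.

The clopen subsets of $\F(\Gamma)$ are the closures of the first-order definable languages; see~\cite{vGSmodel}. Hence a map between sets of words that is given by a first-order interpretation extends continuously to the closure of its domain.

\begin{Def}[Existential sentences]
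Terms are built from variables, $1$ and the letters of a finite alphabet $X$ by products and $\omega$-powers. The \emph{atoms} are $t=t'$, $t\in\ov L$ and $\Fin(t)$. Here $\ov L$ is the closure of a language given by a nondeterministic automaton, and $\Fin(t)$ means $t\in X^*$. An \emph{existential sentence} is the existential closure of a Boolean combination of atoms. It is interpreted in $\F(X)$, and $X$ is part of the input.
\end{Def}

Let $M$ be a finite $X$-generated monoid and let $L_s$ be the set of words representing $s\in M$. By~\cite[Theorem~2.6]{HRS}, a subset $Y$ and a submonoid $H$ form an $\mathbf A$-stable pair exactly when
\begin{equation}\label{stable}
\exists x\,\exists (y_h)_{h\in H}\quad \bigwedge_{s\in Y}x\in\ov{L_s}\ \wedge\ \bigwedge_{h\in H}\bigl(y_h\in\ov{L_h}\wedge xy_h=x\bigr).
\end{equation}
The same theorem gives sentences of polynomial length for pointlikes, idempotent pointlikes and inevitable graphs.

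We record all constraints at once in the monoid $B_m$ of binary relations on $\{1,\dots,m\}$. For $s\in B_m$, let $s^\omega$ be its idempotent power and let $s^\sharp=\bigcup_{k\geq 0}s^\omega s^k$.

\begin{Def}[Values]
A \emph{valued alphabet} is a set $\Gamma$ with a homomorphism $\mu\colon\Gamma^*\to B_m$. The \emph{value} $\mu(w)$ of $w\in\F(\Gamma)$ consists of those $(i,j)$ for which $w$ is a limit of words $u$, over a finite subalphabet, with $(i,j)\in\mu(u)$.
\end{Def}

If $\mu$ gives the transitions of an automaton for $L$, then $w\in\ov L$ if and only if $\mu(w)$ relates an initial state to a final state.

\begin{Lemma}\label{values}
Let $\Gamma$ and $\Delta$ be finite valued alphabets.
\begin{enumerate}
\item The map $\mu\colon\F(\Gamma)\to B_m$ is a homomorphism.
\item Every $w$ has a clopen neighbourhood whose elements $v$ satisfy $\mu(v)\subseteq\mu(w)$.
\item If $a$ is a letter, then $\mu(a^\omega)=\mu(a)^\sharp$.
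\item Let $\theta$ be a continuous map from a clopen subset of $\F(\Gamma)$ to $\F(\Delta)$. If $\mu(w)\subseteq\mu(\theta(w))$ for all words in its domain, then this holds on the whole domain.
\end{enumerate}
\end{Lemma}
\begin{proof}
Let $M=\mu(\Gamma^*)$. Then $\mu(w)$ is the union of the set $\{s\in M\mid w\in\ov{L_s}\}$, which depends homomorphically on $w$ by~\cite[Lemma~4.4]{HRS}. This gives (1). Each condition $(i,j)\in\mu(w)$ is closed in $w$, which gives (2) and (4). For (3), the words near $a^\omega$ are the large powers of $a$.
\end{proof}

\section{Blocks}
Let $\Gamma=A\sqcup B$ be a finite valued alphabet. A \emph{block} is an element of $B\F(A)$. Let $P=\{1\}\cup B\F(\Gamma)$, the closure of $(BA^*)^*$. A finite set of blocks will be regarded as a valued alphabet, each block keeping its value.

\begin{Lemma}\label{blocks}
Let $D$ be a finite set of blocks.
\begin{enumerate}
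\item Each $w\in\F(\Gamma)$ is uniquely a product of an element of $\F(A)$ and an element of $P$. Each $w\notin\F(A)$ is uniquely of the form $\lambda(w)\kappa(w)\rho(w)$ with $\lambda(w)\in\F(A)$, $\kappa(w)\in P$ and $\rho(w)$ a block.
\item There are a finite set of blocks $\Delta\supseteq D$ and a continuous homomorphism $\chi\colon P\to\F(\Delta)$ that sends blocks to letters, sends each $d\in D$ to the letter $d$, and satisfies $\mu(w)\subseteq\mu(\chi(w))$.
\item The natural homomorphism $\theta\colon\F(D)\to\F(\Gamma)$ is injective and preserves values.
\end{enumerate}
\end{Lemma}
\begin{proof}
On words, the factors in (1) are given by first-order interpretations, so they extend continuously. This proves existence. Approximating the factors of any such factorization by words of the same kind proves uniqueness.

For (2), Lemma~\ref{values}(2) and compactness give a finite set of blocks $\Delta\supseteq D$ and a partition of the space of blocks into clopen sets $O_d$, $d\in\Delta$, such that $\mu(v)\subseteq\mu(d)$ for $v\in O_d$, and $d\in O_d$ for $d\in D$. Replacing each block of a word by the name of its part is a first-order interpretation and a homomorphism. Its extension $\chi$ is as required, by Lemma~\ref{values}(4).

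Finally, $\chi\theta$ is the identity, and $\mu(w)\subseteq\mu(\theta(w))\subseteq\mu(\chi\theta(w))=\mu(w)$.
\end{proof}

Taking $A=\emptyset$ in (1) shows that every $w\ne1$ has a last letter, which can be cancelled. The same is true of the first letter.

\section{Witnesses among $\omega$-words}\label{s:omega}
The following is a reducibility statement in the sense of~\cite{AS}. The cases of pointlikes and idempotent pointlikes are in~\cite{ACZ}.

\begin{Prop}\label{reduce}
Let $\Gamma$ be a finite valued alphabet and let $E\supseteq\Gamma\cup\{1\}$ be a finite subset of $\F(\Gamma)$. Let $I\subseteq E\setminus\{1\}$ be such that $u^\omega\in E$ for $u\in I$. Then there is a map $\tau\colon E\to W(\Gamma)$, fixing $\Gamma\cup\{1\}$, with:
\begin{enumerate}
\item $\tau(uv)=\tau(u)\tau(v)$ whenever $u,v,uv\in E$;
\item $\tau(u^\omega)=\tau(u)^\omega$ for $u\in I$;
\item $\mu(w)\subseteq\mu(\tau(w))$ for $w\in E$.
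\end{enumerate}
\end{Prop}
\begin{proof}
Let $T$ be the semigroup $\mu(\F(\Gamma)\setminus\{1\})$. Let $\ell$ be the least length of a word in $I$, or $\infty$ if there is none. We use lexicographic induction on $(|T|,|I|,\ell,|\Gamma|)$, which does not involve $E$. The case $\Gamma=\emptyset$ is trivial.

A partition $\Gamma=A\sqcup B$ splits the problem in two. Apply Lemma~\ref{blocks}(2) to $D=\{\rho(u)\lambda(v)\mid u,v\in E\setminus\F(A)\}$. The \emph{lower problem} has alphabet $A$ and set $I\cap\F(A)$. The \emph{upper problem} has alphabet $\Delta$ and set
\[\{\chi(\kappa(u)\rho(u)\lambda(u))\mid u\in I\setminus\F(A)\}.\]
Suppose they have solutions $\tau_0$ and $\tau_1$, defined on finite sets containing all the arguments and partial products used below. Extend $\tau_0$ to blocks by $\tau_0(bu)=b\tau_0(u)$, and let $\psi\colon\F(\Delta)\to\F(\Gamma)$ be the continuous homomorphism with $\psi(d)=\tau_0(d)$. Put $\tau=\tau_0$ on $E\cap\F(A)$, and otherwise
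\[\tau(w)=\tau_0(\lambda(w))\cdot\psi\tau_1\chi(\kappa(w))\cdot\tau_0(\rho(w)).\]
This fixes $\Gamma\cup\{1\}$. It satisfies (3) because $\tau_0,\chi,\tau_1,\psi$ can only enlarge values. If $u$ or $v$ lies in $\F(A)$, then (1) follows from (1) for $\tau_0$. Otherwise $\kappa(uv)=\kappa(u)d\kappa(v)$ with $d=\rho(u)\lambda(v)\in D$, and (1) follows from $\psi\tau_1\chi(d)=\tau_0(\rho(u))\tau_0(\lambda(v))$. In the same way, (2) follows for $u\notin\F(A)$ from
\[u^\omega=\lambda(u)\cdot(\kappa(u)\rho(u)\lambda(u))^\omega\kappa(u)\cdot\rho(u).\]
By Lemma~\ref{blocks}(3), the semigroup of the upper problem lies in $\mu(B)T^1\subseteq T$.

If $\ell<\infty$, take $A=\{a\}$ for a letter $a$ of a shortest word in $I$. The identity map solves the lower problem. The upper problem has smaller $|I|$, or the same $|I|$ and smaller $\ell$. So assume $\ell=\infty$. If $\mu(b)T^1\ne T$ for some letter $b$, take $B=\{b\}$. The lower problem then has fewer letters, and the upper problem has a smaller semigroup. If $T^1\mu(b)\ne T$, argue dually.

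It remains to treat the case in which $\ell=\infty$ and $\mu(b)T^1=T=T^1\mu(b)$ for every letter $b$. The values of the letters lie in one $\mathscr H$-class of $T$. If two of them, $s$ and $s'$, are different, then $s'\in sT=s^2T^1$, so $s\mathrel{\mathscr R}s^2$ and this class is a group. Thus $\mu(\Gamma^+)$ is a group or is cyclic. Either way, its minimal ideal is a group $G$ that contains the values of all long words. Hence $\mu(w)\subseteq\bigcup G$ for infinite $w$. Choose words $v_h\ne1$ of value $h$, for $h\in G$, and put $e_0=\prod_{h\in G}v_h^\omega$. Since $\mu(v_h^\omega)\supseteq 1_G\cup h$, we have $\mu(e_0)\supseteq\bigcup G$. Every value contains the value of a word, so every element with the factor $e_0$ has a value containing $\bigcup G$.

The finite prefixes of an infinite $w\in E$ define a right-infinite word $\vec w$. Group these into classes by the relation of having a common suffix. Choose a common suffix $\zeta$ for each class, taking $\zeta=z^\infty$ with $z$ primitive if the class is ultimately periodic. Write $\vec w=v\zeta$, and put $p(w)=vz^\omega$ in the periodic case and $p(w)=v$ otherwise. This does not depend on $v$. So $p(uw)=up(w)$ for words $u$, and $p(ww')=p(w)$, whenever the arguments lie in $E$. Define $q(w)$ dually from suffixes.

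List the elements $q(w)p(w')$ as $f_1,\dots,f_k$, and put $e_i=(e_{i-1}f_i)^\omega e_{i-1}$. Then $e_if_ie_i=e_i$. Since also $e_i=e_{i-1}(f_ie_{i-1})^\omega$, the equality $e_{i-1}fe_{i-1}=e_{i-1}$ implies $e_ife_i=e_i$. So $e=e_k$ satisfies $ef_ie=e$ for all $i$. Let $\tau$ fix words, and put $\tau(w)=p(w)eq(w)$ for infinite $w$. Properties (1) and (3) follow from the above. Each $u\in I$ is infinite, so $\tau(u^\omega)=\tau(u)$ is idempotent, which gives (2).
\end{proof}

\begin{Cor}\label{witness}
A true existential sentence has witnesses in $W(X)$. This remains so if $\leq_{\mathscr R}$, $\leq_{\mathscr L}$ and $\leq_{\mathscr J}$ are allowed in atoms.
\end{Cor}
\begin{proof}
We may suppose that the sentence is a conjunction of atoms and negated atoms. An unnegated Green's relation is an equation with new variables. Every infinite element has an idempotent factor other than $1$~\cite{Almeida:book}, so $\neg\Fin(t)$ can be replaced by $t=xyz\wedge y=y^2\wedge y\ne1$.

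Fix witnesses in $\F(X)$. The negated atoms and the atoms $\Fin(t)$ are now open conditions. So there is a continuous homomorphism $\varphi$ onto a finite aperiodic monoid $M$ such that they hold for all assignments with the same image under $\varphi$. Let $\mu$ describe the disjoint union of the automata in the sentence and the right Cayley graph of $M$. Then $\mu(w)\subseteq\mu(w')$ implies $\varphi(w)=\varphi(w')$. Apply Proposition~\ref{reduce}, with $E$ containing the interpretations of all subterms and $I$ consisting of the nontrivial bases of the $\omega$-powers.
\end{proof}

\section{Eliminating a letter}
From now on a value includes one more bit, which records finiteness. Thus values lie in $S=B_m\times(\{0,1\},\cdot)$, the letters of $X$ have bit $1$, infinite elements have bit $0$, and $(s,\varepsilon)^\sharp=(s^\sharp,0)$. A non-erasing substitution that preserves the bits of letters preserves all bits. So Lemma~\ref{values}(1),(3) and Lemma~\ref{blocks}(3) remain true.

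\subsection{The new alphabet}
For $a\in\Gamma$, let $\Gamma/a$ be the valued alphabet of all blocks $[ba^k]$ with $b\in\Gamma\setminus\{a\}$ and $k\in\Nb$. We identify $[ba^0]$ with $b$. By Lemma~\ref{blocks}(3), we may regard $W(\Gamma/a)$ as a submonoid of $W(\Gamma)$, with the same values. A \emph{power of $a$} is any $a^k$ with $k\in\Nb$.

A \emph{tower} over $\Gamma$ is a sequence $z_1,\dots,z_k$ of $\omega$-words other than $1$ such that $z_i\in M_{i-1}$, where $M_i$ is the monoid generated by $\Gamma\cup\{z_1^\omega,\dots,z_i^\omega\}$. Its \emph{span} is $M_k$. Every finite subset of $W(\Gamma)$ lies in a span. Spans are closed under deleting a last letter, by induction and the identity $z^\omega=z^\omega z$.

\begin{Lemma}\label{tower}
Each $w\in W(\Gamma)$ is uniquely $a^lw'$ with $l\in\Nb$ and $w'\in W(\Gamma/a)$. Given a tower over $\Gamma$, delete the terms that are powers of $a$, and replace each other term $a^ly$, where $y\in W(\Gamma/a)$, by $ya^l$. The result is a tower over $\Gamma/a$, whose span contains $w'$ for each $w$ in the old span.
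\end{Lemma}
\begin{proof}
Uniqueness is Lemma~\ref{blocks}(1). Suppose inductively that $M_i\subseteq a^{\Nb}M_i'$, where $M_i'$ is the span of the new terms obtained so far. If $z_{i+1}$ is a power of $a$, then $z_{i+1}^\omega=a^\omega$. Otherwise $z_{i+1}=a^ly$ with $1\ne y\in M_i'$. Then $ya^l\in M_i'$, because it comes from $y$ by changing the last letter, and $z_{i+1}^\omega=a^l(ya^l)^\omega y$. For the same reason, $a^{\Nb}M_{i+1}'$ is a monoid, and so it contains $M_{i+1}$.
\end{proof}

\subsection{Systems and moves}
\begin{Def}[Systems]
A \emph{system} over $\Gamma$ has finitely many variables $x$, each with a prescribed value $s_x\in S$, and finitely many conditions of the forms
\[U=V,\qquad U\ne V,\qquad Y=L(UV)^\omega UR.\]
Capital letters denote words in letters and variables. In the third form, called a \emph{power condition}, $L,V,R$ are constant, and $U$ is constant or a single variable. A \emph{solution} is an assignment in $W(\Gamma)$ with the prescribed values that satisfies all conditions. The system is \emph{trivial} if assigning $1$ to all variables is a solution.
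\end{Def}

The \emph{size} is the number of occurrences of letters, the word $U$ of a power condition being counted once. The \emph{width} is the total number of variables, conditions and occurrences of variables, a variable $U$ being counted twice. Throughout, $n\geq1$ is a bound on the width. Triviality is easy to test, since a constant power condition holds only when $UV=1$ and $Y=LR$.

A \emph{move at $a$} turns a system over $\Gamma$ into one over $\Gamma/a$ in three steps. Adjacent powers of $a$ are always merged, and $a^0$ is deleted.

\emph{Step 1.} For each variable $x$, substitute one of $a^l$, $a^lx$ and $a^lxba^r$, where $l,r\in\Nb$ and the letter $b\neq a$ depend on $x$. In the last case $x$ is \emph{popped}. Prescribe new values so that the substituted expression has value $s_x$.

\emph{Step 2.} Rewrite each power condition as follows.
\begin{enumerate}
\item[(a)] If $UV$ is a power of $a$, the right side is some $La^kR$, and we treat the condition as an equation. If $U$ is a power of $a$ and $V$ is not, replace $(U,V,R)$ by $(UV,1,UR)$.
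\item[(b)] Remove the initial power of $a$ from $U$, and append it to both $L$ and $V$.
\item[(c)] If $U$ contains a popped variable, or if $U$ is constant and $V$ or $R$ begins with $a$, remove the final block $ba^r$ from $U$, and prefix it to both $V$ and $R$.
\end{enumerate}
None of these operations changes the element denoted by the right side.

\emph{Step 3.} The move is permitted only if no variable is now immediately followed by a power of $a$, and if in each power condition neither $V$ nor $R$ begins with $a$. Each word is then a power of $a$ followed by a word in $\Gamma/a$ and the variables. In an equation we require the two initial powers to be equal, and delete them. We do the same with $Y$ and $L$ in a power condition. In an inequation we delete them if they are equal, and otherwise we discard the inequation.

Moves do not increase the width. Uniqueness in Lemma~\ref{tower} gives the following.

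\begin{Lemma}\label{sound}
Let a move turn $\Sigma$ into $\Sigma'$. An assignment in $W(\Gamma/a)$ with the new prescribed values solves $\Sigma'$ if and only if its composite with the substitution of Step~1 solves $\Sigma$.\qed
\end{Lemma}

\subsection{Following a solution}
Let $\sigma$ be a solution. The \emph{continuation} of an occurrence of $x$ is the part of its word to the right of it; if $U=x$ in a power condition, the continuations are $Vx$ and $R$. Say that $x$ is \emph{followed by} a letter $c$ if the image under $\sigma$ of one of its continuations begins with $c$.

The \emph{canonical move} at $a$ is defined as follows. If $\sigma(x)$ is a power of $a$, substitute that power. Otherwise split off the initial power of $a$ from $\sigma(x)$ and, if $x$ is followed by $a$, also pop the last block of $\sigma(x)$. This move is permitted, and what remains of the $\sigma(x)$ solves the new system.

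Call a letter \emph{critical} if it follows a variable, or if it is the first letter of $\sigma(U)$, $V$ or $R$ in a power condition. There are at most $3n$ critical letters. The canonical move removes all occurrences of $a$. It adds one letter for each occurrence of a popped variable, and one for each application of (c) to a constant $U$. So it adds at most $n$ letters, and none if $a$ is not critical.

\begin{Prop}\label{complete}
Let $\Lambda\geq 3n^2+n$. Every solvable system of size at most $\Lambda$ leads to a trivial system by moves through systems of size at most $\Lambda$.
\end{Prop}
\begin{proof}
Take a solution $\sigma$ in the span of a tower $z_1,\dots,z_k$. Its \emph{complexity} is $(k,|z_1|)$ if $k>0$, and $(0,\sum_x|\sigma(x)|)$ if $k=0$, ordered lexicographically. By Lemma~\ref{tower}, no canonical move increases the complexity. A move at a letter of $z_1$, or of some $\sigma(x)$ when $k=0$, decreases it. Make such a move whenever the size is at most $3n^2$. When the size is larger, some letter occurs more than $n$ times or some occurring letter is not critical, and the move at that letter decreases the size. We eventually reach complexity $(0,0)$, and then the system is trivial.
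\end{proof}

The \emph{type} of a system is its class under renaming of variables and value-preserving renaming of letters. Solvability over $\Gamma$ depends only on the type, since a renaming within $\Gamma$ extends to a value-preserving permutation. The number of types of width at most $n$ and size at most $\Lambda$ is bounded by some $K=2^{\mathrm{poly}(m,n,\Lambda)}$.

A move \emph{uses} the letters of the system, the letter $a$ and the popped letters $b$. It is \emph{available} over an alphabet that has, for each value, at least as many letters as the move uses. In that case it can be carried out, on some system of the given type, at any chosen letter of value $\mu(a)$.

\begin{Lemma}\label{exponents}
Without changing the letters used or the resulting type, the finite exponents of a move can be taken to have $\mathrm{poly}(m,n,\Lambda)$ binary digits.
\end{Lemma}
\begin{proof}
Keep the exponents that are $0$ or $\omega$. Whether the move is permitted, and its resulting type, then depend only on the values $\mu(a^k)$ of the other exponents and on the order relations among polynomially many sums of exponents and small constants. Prescribing $\mu(a^k)$ amounts to an equation $k=k_0+k_1j$, with constants $k_0,k_1\leq|S|$ and a new unknown $j$. A solvable linear system over $\mathbb N$ has a solution of polynomial bit length~\cite{Papadimitriou}.
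\end{proof}

\section{Rich alphabets}
Define the \emph{rank} of a relation to be the least number of rectangles of which it is the union, and put $\rk(s,\varepsilon)=\rk s+\varepsilon$. Ranks in $S$ lie between $0$ and $m+1$, and $\rk(st)\leq\min(\rk s,\rk t)$.

\begin{Lemma}\label{rank}
If $s\in S$ and $s^\sharp\ne s^\omega$, then $\rk s^\sharp<\rk s$.
\end{Lemma}
\begin{proof}
Since $s^\sharp=ss^\sharp$ and the claim is clear for the bit, it suffices to treat $s\in B_m$. For an idempotent relation $e$, call $k,k'$ equivalent if $(k,k'),(k',k)\in e$. This is an equivalence relation on the points carrying a loop. Each $(i,j)\in e$ factors as $(i,k),(k,j)\in e$ through such a point, so one rectangle for each class covers $e$. Loops at inequivalent points lie in no common rectangle inside $e$. So $\rk e$ is the number of classes.

Let $e=s^\omega$ and $G=\{es^k\mid k\geq 0\}$. The idempotent $s^\sharp=\bigcup G$ contains $e$ and has the same loops. If $\rk s^\sharp\geq\rk s\geq\rk e$, it therefore has the same classes. Let $g\in G$ have inverse $g'$, and let $(k,k)\in e=gg'$. Then $(k,k')\in g$ and $(k',k)\in g'$ for some $k'$. These two points are equivalent, so $(k,k)\in ge=g$. Hence $e\subseteq ege=g$ for all $g\in G$. It follows that $g=ge\subseteq gg'=e$, that is, $s^\sharp=e$.
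\end{proof}

Let $C(\Gamma)$ be the closure of $\mu(\Gamma)$ under products and $\sharp$. In space estimates we use Savitch's theorem for reachability problems, and the fact that polynomially many nested subroutine calls, each using the same polynomial amount of space, can be run in polynomial space.

\begin{Lemma}\label{closure}
Given a subroutine for membership in $\mu(\Gamma)$, membership in $C(\Gamma)$ can be decided in additional space $\mathrm{poly}(m)$.
\end{Lemma}
\begin{proof}
Let $C_0=\mu(\Gamma^+)$, and let $C_{i+1}$ be the semigroup generated by all $s$ and $s^\sharp$ with $s\in C_i$. By Lemma~\ref{rank} and induction on the construction of an element, $C_i$ contains every element of $C(\Gamma)$ of rank at least $m+1-i$. So $C(\Gamma)=C_{m+1}$. Membership in $C_{i+1}$ is a reachability problem on $S$ with calls to $C_i$.
\end{proof}

Fix $\Lambda\geq3n^2+n$ and put
\begin{equation}\label{threshold}
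N=K(n+1)+\Lambda+|S|.
\end{equation}
A letter is \emph{rich} if at least $N$ letters of its alphabet have its value, and \emph{poor} otherwise.

\begin{Prop}\label{rich}
Suppose that all letters of $\Gamma$ are rich. A system $\Sigma$ over $\Gamma$ of size at most $\Lambda$ is solvable if and only if its type leads to a trivial type, through types of size at most $\Lambda$, by moves using only letters with values in $C(\Gamma)$.
\end{Prop}
\begin{proof}
Necessity follows from Proposition~\ref{complete}, since $C(\Gamma/a)\subseteq C(\Gamma)$.

For the converse, take a shortest such sequence; it has at most $K$ moves. Enlarge $\Gamma$ to $\Delta$ by infinitely many letters of each value in $C(\Gamma)$. All the moves are available over $\Delta$ and over the alphabets obtained from it by eliminations. By Lemma~\ref{sound}, $\Sigma$ has a solution over $\Delta$. Undoing a move increases the number of distinct letters in a solution by at most $n+1$. So we may assume that the set $Q$ of letters in $\Sigma$ and in this solution has at most $K(n+1)+\Lambda$ elements.

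List $C(\Gamma)$ as $s_1,s_2,\dots$ so that each term lies in $\mu(\Gamma)$ or comes from earlier terms by a product or by $\sharp$. We choose distinct letters $c_i\in\Gamma\setminus Q$ and $\omega$-words $t_i$ over $\{c_1,\dots,c_{i-1}\}$ with $\mu(c_it_i)=s_i$. If $s_i\in\mu(\Gamma)$, take $t_i=1$. If $s_i=s_js_k$ or $s_i=s_j^\sharp$, take $c_i$ of the same value as $c_j$, and take $t_i=t_jc_kt_k$ or $t_i=t_j(c_jt_j)^\omega$, respectively. Here $\mu((c_jt_j)^\omega)=s_j^\sharp$, by Lemma~\ref{blocks}(3) for the single block $c_jt_j$.

Replace each $y\in Q\setminus\Gamma$ of value $s_i$ by $b_yt_i$, where $b_y\in\Gamma$ is a further unused letter of value $\mu(c_i)$. There are enough letters by~\eqref{threshold}. By Lemma~\ref{blocks}(3), with $A$ the set of the $c_i$, this substitution is injective on $\F(Q)$ and preserves values. So it yields a solution over $\Gamma$.
\end{proof}

\section{Arbitrary alphabets}
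We shall make all letters rich in polynomially many rounds of eliminations. Between rounds we add letters that stand for long words.

\subsection{Adding letters}
\begin{Def}[Flexible values]
A value $s$ is \emph{flexible} over $\Gamma$ if there are $p,z,q\in\Gamma^+$ such that $|z|\leq|S|$, $\mu(pz)=\mu(p)$, $\mu(pq)=s$, and neither $pz$ nor $zq$ has period $|z|$. The \emph{enrichment} of $\Gamma$ is obtained by adding infinitely many letters of each flexible value.
\end{Def}

\begin{Lemma}\label{enrich}
A system over $\Gamma$ that is solvable over the enrichment of $\Gamma$ is solvable over $\Gamma$.
\end{Lemma}
\begin{proof}
We remove the added letters from a solution one at a time, working over a finite subalphabet. Let $y$ be such a letter, take $p,z,q$ for its value, and let $\theta_k$ substitute $pz^kq$ for $y$, where $k\in\Nb$. It suffices to show that, for a finite set $E$ of $\omega$-words, some $\theta_k$ is injective on $E$ and preserves its values.

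By induction on terms, an infinite $\omega$-word has ultimately periodic infinite prefix and suffix, and the finite factors of an $\omega$-word all occur in finitely many two-sided words $\cdots fffghhh\cdots$. For large $k$, such a word has no factor $pz^kq$. Indeed, $z^k$ would overlap one of the tails, say $h^\infty$, in at least $|h|+|z|$ positions. Then $h^\infty$ would have period $|z|$ and would contain $zq$. So we can fix $k$ with $k|z|\geq|pzq|$ such that the clopen set
\[O=\{u\mid w=pz^kq\text{ is not a factor of }\theta_\omega(u)\}\]
contains $E$.

If the middle parts $z^k$ of two occurrences of $w$ in a word overlap in at least $|z|$ positions, they lie in the same maximal factor of period $|z|$. That factor begins at a fixed position of $w$, since $pz$ lacks this period. So the two occurrences coincide.

Let $u\in O$ be a word, and suppose that $\theta_k(u)$ has an occurrence of $w$ other than the images of the letters $y$. By the preceding paragraph, it contains none of the substituted factors $z^k$ entirely. We can therefore insert $z^\omega$ at one end of each of them without cutting this occurrence. This makes $w$ a factor of $\theta_\omega(u)$, a contradiction.

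On words in which the occurrences of $w$ are disjoint, let $\delta$ replace each occurrence by $y$. This is a first-order interpretation that preserves values. We have shown that $\delta\theta_k$ is the identity on the words of $O$, and hence on $O$. So $\theta_k$ is injective on $O$, and it preserves values there by Lemma~\ref{values}(4), applied to $\theta_k$ and to $\delta$.
\end{proof}

\subsection{Rounds}
Let $\Gamma_0$ be the enrichment of $X$. In \emph{round} $t$ we eliminate, in some order, the poor letters $p_1,\dots,p_h$ of $\Gamma_t$; here $h<N|S|$. The enrichment of the result is $\Gamma_{t+1}$. After $p_1,\dots,p_i$ have been eliminated, the letters are exactly
\begin{equation}\label{letters}
\begin{aligned}
&bp_1^{k_1}\cdots p_i^{k_i}&&(b\text{ rich in }\Gamma_t),\\
&p_j&&(j>i),\\
&p_jp_l^{k_l}\cdots p_i^{k_i}&&(l\leq i,\ l<j,\ k_l\geq1),
\end{aligned}
\end{equation}
with exponents in $\Nb$. Put $d=m^2+2$, so that $2^d=2|S|$, and put $t_0=(m+2)(2d+1)$.

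\begin{Lemma}\label{terminate}
Whatever the orders of elimination, all letters of $\Gamma_{t_0}$ are rich.
\end{Lemma}
\begin{proof}
A poor letter of $\Gamma_{t+1}$ has the third form in~\eqref{letters}, so it is a product of at least two poor letters of $\Gamma_t$. If one of them, $p$, has exponent $\omega$, then $\mu(p)^\sharp\ne\mu(p)^\omega$. Otherwise infinitely many finite exponents would give letters of the same value. So $\rk\mu(p^\omega)<\rk\mu(p)$ by Lemma~\ref{rank}.

The greatest rank of the value of a poor letter thus never increases. It suffices to show that it drops within $2d+1$ rounds. For this we show that the exponent $\omega$ is met whenever a poor letter $c$ of $\Gamma_{t+2d+1}$ is expanded down to $\Gamma_t$.

Suppose it is not. Then $c=c_1\cdots c_k$, where $k\geq4|S|$ and each $c_i\in\Gamma_{t+d}$ is a word of length at least $2|S|$ in poor letters of $\Gamma_t$. By the pigeonhole principle, $c=pzq$ over $\Gamma_t$, with $z$ inside $c_{|S|+1}$, $1\leq|z|\leq|S|$ and $\mu(pz)=\mu(p)$.

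If $pz$ or $zq$ has period $|z|$, then so does a product of $|S|$ consecutive $c_i$. Two of its $|S|+1$ cut points are congruent modulo $|z|$. Hence some $c_i\cdots c_j$ is a positive power of a word $v$ of length $|z|$. Since $W(\Gamma/a)$ consists of the $\omega$-words not beginning with $a$, it contains a word as soon as it contains a positive power of it. Applying this at each elimination shows that $v$ is a word over $\Gamma_{t+d}$. By unique factorization, $v$ begins with $c_i$, which is longer than $v$. This is impossible.

Therefore $\mu(c)=\mu(pq)$ was flexible when $\Gamma_t$ was formed. Infinitely many letters of that value were added and never eliminated, so $c$ is rich, a contradiction.
\end{proof}

Fix the lexicographic order on $S$. An order of elimination in a round is \emph{standard} if, after at most $n$ initial letters, the remaining poor letters are taken in order of their values. The \emph{supply} of an alphabet assigns to each $s\in S$ the number of letters of value $s$, truncated at $N$.

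\begin{Lemma}\label{supply}
Suppose that the first $t_0$ rounds use standard orders, and that the values of their initial letters are given. Then each $\mu(p_i)$, and each entry of the supply at each moment of these rounds, is computable in space $\mathrm{poly}(m,n,\Lambda)$.
\end{Lemma}
\begin{proof}
Given the supply of $\Gamma_t$, the values $s_i=\mu(p_i)$ are found by counting. Regard supplies as elements of the monoid semiring of $S$ over $\{0,\dots,N\}$, with truncated arithmetic. Let $\beta$ be the supply of the rich letters, and let $\pi_i=\sum_{k\in\Nb}\mu(p_i^k)$, whose coefficients are read off from the powers of $s_i$. By~\eqref{letters}, the supply after $i$ eliminations is
\[\beta\pi_1\cdots\pi_i+\sum_{j>i}s_j+\sum_{l\leq i}\ \sum_{j>l}s_js_l\pi_l\cdots\pi_i.\]
A coefficient of a product of exponentially many factors is computed by splitting the product in half and summing over $S\times S$. This recursion has polynomial depth.

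Flexibility can also be decided from the supply. The two failures of periodicity involve four positions, so four letters of each value suffice. Guess $|z|$, and then guess $pzq$ letter by letter, storing the current values, the letters to be compared, and counters up to $|z|$. This is a reachability problem with states of polynomial length. Finally, the calls to earlier rounds are nested to depth $O(t_0)$.
\end{proof}

\begin{Lemma}\label{round}
For a solvable system over $\Gamma_t$, there is a standard order in which the canonical moves of round $t$ never increase the size by more than $n^2+n$ in total.
\end{Lemma}
\begin{proof}
Call the poor letters of $\Gamma_t$ that have not yet been eliminated \emph{pending}. Call $x$ \emph{safe} if $\sigma(x)$ does not end with a pending letter, or if $x$ is followed by no pending letter. A variable of the second kind is not popped again in this round, and stays of that kind. A variable of the first kind stays so until it is popped, and it is then of the second kind. So a safe variable remains safe while it is present, and is popped at most once.

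If $x$ is not safe, eliminate the last letter $a$ of $\sigma(x)$. Then $x$ disappears, or its image ends with some $[ba^r]$ with $r\geq1$, or it is followed only by letters of this form. These letters are not pending. Thus at most $n$ moves, adding at most $n^2$ letters, make every variable safe.

Take the other letters in order of their values. Pops add at most one letter for each occurrence of a variable. If (c) is applied to a power condition whose $U$ was already constant before the move, then an occurrence of $a$ is also removed from that condition. So (c), applied to constant words, increases the size at most once for each condition. The rest of the round therefore adds at most $n$ letters.
\end{proof}

\subsection{The existential theory}
\begin{Thm}\label{main}
Deciding whether an existential sentence holds in $\F(X)$ is \PSPACE-complete.
\end{Thm}
\begin{proof}
By Savitch's theorem, a nondeterministic algorithm suffices for the upper bound. Let $\mu$ describe the disjoint union of the automata in the sentence. Introduce a variable for each subterm, writing $y=x^\omega$ as the power condition $y=x^\omega x$. Guess a value for each variable, which determines the truth of the atoms $t\in\ov L$ and $\Fin(t)$. Guess the truth of each atom $t=t'$, impose the corresponding equation or inequation, and check that the Boolean combination is true. By Corollary~\ref{witness}, the sentence holds if and only if some system $\Sigma$ obtained in this way is solvable.

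Let $n$ bound the width of $\Sigma$, and let $\Lambda$ be its size plus $(t_0+3)(n^2+n)$. Since $t_0$ depends only on $m$, we can now define $K$ and $N$ as above, and they have polynomially many digits.

The algorithm stores one type, of size at most $\Lambda$. In each of the $t_0$ rounds it guesses and records the values of the initial letters of a standard order. For each $p_i$ in turn, it guesses a move at a letter of value $\mu(p_i)$, with exponents as in Lemma~\ref{exponents}. It checks by Lemma~\ref{supply} that the move is available; the truncated supply suffices because a move uses at most $\Lambda+n+1\leq N$ letters. After these rounds all letters are rich, by Lemma~\ref{terminate}. The algorithm then guesses, move by move, a sequence as in Proposition~\ref{rich}, checking values by Lemma~\ref{closure}. All this takes polynomial space.

If the algorithm accepts, then $\Sigma$ is solvable, by Proposition~\ref{rich} and Lemmas~\ref{sound} and~\ref{enrich}. If $\Sigma$ is solvable, then Lemma~\ref{round} and Proposition~\ref{rich} provide an accepting computation.

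For the lower bound, the closures of a rational language $L$ and of its complement are disjoint exactly when $L$ is star-free. That property is \PSPACE-hard for deterministic automata~\cite{ChoHuynh}.
\end{proof}

\begin{Cor}
Universal sentences, and in particular implications between equations of $\omega$-terms, are decidable over $\F(X)$ in polynomial space.
\end{Cor}

\begin{Cor}
The $\mathbf A$-stable pairs of a finite monoid, and the $\mathbf A$-inevitable labellings of arbitrary finite graphs, can be recognized in polynomial space.
\end{Cor}

The last bound is optimal. Star-free separation is \PSPACE-hard for languages given by monoids~\cite{PZcomplex}, and it amounts to polynomially many instances of~\eqref{stable} with $|Y|\leq2$ and $H=\{1\}$. Theorem~\ref{main} also cannot be extended by an alternation of quantifiers, because $\Fin$ defines $X^*$, whose $\forall\exists$-theory is undecidable~\cite{Durnev}.

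\section{Green's relations}
We now allow $\leq_{\mathscr R}$, $\leq_{\mathscr L}$ and $\leq_{\mathscr J}$ in atoms. Only their negations need attention. We use the fact that every factor of an $\omega$-word is an $\omega$-word; see~\cite{vGSmodel}.

\begin{Def}[Avoidance conditions]
A \emph{right context} $K^+=\bigcup_{C\in\mathcal C}CQ_C$ is given by a finite prefix-closed set $\mathcal C\ni1$ of words and by sets $Q_C\subseteq\Gamma$. Each $C\neq1$ counts as one occurrence of its last letter. The letters belonging to $\mathcal C\cup Q_1$ are called \emph{initial}. \emph{Left contexts} $K^-=\bigcup P_CC$ are dual. An \emph{avoidance condition} requires that $V$ have no factor in $K^-UK^+$, where $U$ and $V$ are words in letters and variables.
\end{Def}

Adjoin end markers $\vdash$ and $\dashv$ to $X$, and constrain the variables to $\ov{X^*}$. Then $x$ is a factor of $y$ if and only if ${\vdash}y{\dashv}$ has a factor in $PxQ$, where $P$ and $Q$ are the whole alphabet. For prefixes take $P=\{\vdash\}$, and for suffixes take $Q=\{\dashv\}$. By Corollary~\ref{witness}, it is thus enough to decide the solvability of systems with avoidance conditions.

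For $P\subseteq\Gamma$, let $P[j]$ be the set of letters of $\Gamma/a$ with a suffix in $Pa^j$. Let $v,y\in W(\Gamma/a)$, and let $c\neq a$ be a letter. Lemma~\ref{tower} gives two rules.
\begin{enumerate}
\item[(i)] Over $\Gamma$, the element $v$ has a factor in $Pa^jyca^i$ if and only if, over $\Gamma/a$, it has one in $P[j]\,y\,\{[ca^k]\mid k\geq i\}$.
\item[(ii)] It has a factor in $Pa^j$ if and only if one of its letters in $\Gamma/a$ does.
\end{enumerate}

We extend moves accordingly. As before, no variable may be followed by a power of $a$ after Step~1. We also require that $V$ not begin with $a$.

Suppose first that $U$ still contains a variable. If $a$ is initial in $K^+$, we require that $U$ end with a constant block $ba^r$, and we \emph{transfer} this block to the front of $K^+$. The new $\mathcal C$ consists of the old words $C$ or, after a transfer, of $1$ and the elements $ba^rC$, all read over $\Gamma/a$. Each element of $K^+$ is now $yca^i$ with $y$ in the new $\mathcal C$, and we put the letters $[ca^k]$, $k\geq i$, into the new $Q_y$. Next remove the initial power $a^l$ from $U$. In the left context, write $Ca^l=a^jC'$ with $C'$ over $\Gamma/a$, and replace $P_CC$ by $P_C[j]C'$. By (i), the new condition is equivalent to the old one.

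If $U$ no longer contains a variable, (i) and (ii) turn the condition into the avoidance of sets $R_1\cdots R_k$ with $R_i\subseteq\Gamma/a$. The number and lengths of these products are bounded in terms of the size and width. We append to $\mu$ an automaton recognizing the words with such a factor, extend the prescribed values of the variables so that $V$ is rejected, and discard the condition. This happens at most once for each condition.

Lemma~\ref{sound} remains true. The canonical move now also pops $x$ if $a$ is initial in $K^+$, the element $\sigma(x)$ is not a power of $a$, and some continuation of $x$ in $U$ has image $1$. The first and last letters of $V$ are declared critical; there are still at most $3n$ critical letters. A canonical move removes all occurrences of $a$ outside right contexts and adds at most $n$ occurrences. It adds none if $a$ is not critical and no transfer occurs.

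We call these \emph{left moves}, and also admit their mirror images, the \emph{right moves}. This makes sense because $L(UV)^\omega UR=LU(VU)^\omega R$.

\begin{Lemma}\label{bounded}
For a system obtained from a sentence, one can compute $\Lambda$ such that, if the system is solvable, it leads to a trivial one by left and right moves through systems of size at most $\Lambda$.
\end{Lemma}
\begin{proof}
We follow the proof of Proposition~\ref{complete}, starting with a tower that involves no end markers. By symmetry, canonical right moves do not increase the complexity either. So it suffices to show that at most $n^2+1$ canonical moves decrease the size whenever it exceeds a suitable polynomial in $n$.

By symmetry, assume that at least half of the occurrences lie outside right contexts. Put $B=2(n^2+n)$, and call a condition \emph{spent} once a transfer has occurred in it during the following procedure. If some letter occurs more than $B$ times, eliminate it on the side that removes at least half of its occurrences. Such a letter involves no end marker, so the move is permitted. Otherwise make a left move at a letter that occurs outside right contexts, is not critical, and is not initial in a spent condition. Stop as soon as the size is below its starting value.

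At most $n$ moves of the second kind add letters, since each of these spends a new condition. So they add at most $n^2$ occurrences in all, while every move removes at least one. The procedure therefore stops after one move of the first kind or after at most $n^2+1$ moves of the second.

It remains to see that a move of the second kind can be made when it is called for. Critical letters then have at most $3nB$ occurrences. Just after the transfer of $ba^r$, all initial letters of that condition have the form $[ba^k]$. Their occurrences come from those of $a$ and $b$, or are new, so there are at most $2B+n$ of them. Each later move raises this number by at most $B+n$. Thus only polynomially many occurrences are excluded. On the other hand, right contexts gain at most $n$ occurrences, so at least half of the starting size, less $n$, lies outside them until we stop.
\end{proof}

We finish with the backward search used for well-structured transition systems~\cite{FS}.

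\begin{Thm}\label{green}
The existential theory of $\F(X)$, with $\omega$-powers, rational constraints, $\Fin$, $\leq_{\mathscr R}$, $\leq_{\mathscr L}$ and $\leq_{\mathscr J}$, is decidable.
\end{Thm}
\begin{proof}
Consider a system obtained from a sentence. Lemma~\ref{bounded} bounds the sizes we need, and hence also the number of states appended to $\mu$. A \emph{configuration} is a system within these bounds, of width at most $n$, together with a finite alphabet, taken up to isomorphism. A \emph{step} is a move followed by restriction to a finite subalphabet containing all occurring letters. A finite sequence of moves involves only finitely many letters. So, by Lemmas~\ref{sound} and~\ref{bounded}, the given system is solvable if and only if steps lead from it to a trivial configuration.

The \emph{colour} of a letter consists of its value and its membership in the sets $P_C$ and $Q_C$. A configuration is determined by a bounded amount of data together with the number of non-occurring letters of each colour. By Dickson's lemma, configurations are well-quasi-ordered by enlargement of the alphabet. The set $\mathcal S_k$ of configurations that reach a trivial one in at most $k$ steps is upward closed. So the increasing sequence $\mathcal S_0,\mathcal S_1,\dots$ stabilizes, and it does so as soon as two consecutive terms agree.

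It is decidable whether a step leads from one given configuration to another. After finitely many choices, this asks for exponents subject to comparisons of sums and to prescribed values of powers of $a$, which is a Presburger condition. A minimal element of $\mathcal S_{k+1}$ outside $\mathcal S_k$ has a step to a minimal element of $\mathcal S_k$. It needs only the letters used by the move and one more letter for each letter of the target. Hence its alphabet has computably bounded size. We can therefore compute the minimal elements of the $\mathcal S_k$ one after another, detect stabilization, and test the given system.
\end{proof}

We do not know whether the theory in Theorem~\ref{green} is also in \PSPACE.

\end{document}
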